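# Canonical bases and link homology for handlebodies via parabolic character sheaves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $\mathrm{GL}_N$ and $\mathrm{SL}_N$ skein algebras of every surface with boundary have a canonical basis which is preserved by the mapping class group and has positive structure constants. Each coefficient of a link in this basis is the Euler characteristic of a bigraded homology. The main tools are a description of links in a handlebody as closed braids on a band surface, and a $t$-exact product on parabolic character sheaves which categorifies the stacking of links.

## 1. Introduction

The type A Hecke algebra carries two structures that have shaped quantum topology. One is the Jones–Ocneanu trace, which produces the HOMFLYPT polynomial of a link in $S^3$ [Jo]. The other is the Kazhdan–Lusztig basis [KL], whose structure constants are positive because they count multiplicities of perverse sheaves, or of Soergel bimodules. Triply graded link homology combines the two [Kh, WW].

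For a link in a handlebody, the polynomial is replaced by an element of a skein module. Writing the handlebody as $\Sigma\times[0,1]$ turns this module into an algebra, which quantizes the character variety of $\Sigma$. In rank two, Asaeda, Przytycki and Sikora categorified the coefficients of a link in the skein module [APS], and Queffelec and Wedrich began the categorification of the algebra [QW]. Rose and Tubbenhauer constructed triply graded invariants of links in handlebodies from singular Soergel bimodules [RT]. These lift particular linear functionals on the skein module. They ask which geometry does for handlebodies what equivariant sheaves on $\mathrm{SL}_n$ do for $S^3$.

This paper supplies such a geometry, and uses it to construct a Kazhdan–Lusztig basis for the whole skein algebra. There are two ideas. First, closing a braid inside a handlebody is modeled by a functor to Lusztig's parabolic character sheaves. Second, stacking two links is modeled by a composite of a $*$-pushforward and a $!$-pushforward, and this composite preserves perversity.

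### 1.1. An overview of the construction

Let $\Sigma$ be a compact, connected, oriented surface with nonempty boundary, and let $N\geq2$. We use two variables related by
$$v=-q .$$
The skein algebra $\mathrm{Sk}_N(\Sigma)$ is spanned over $\mathbb Q(q)$ by crossingless $\mathfrak{gl}_N$ webs on $\Sigma$. It has a bar involution fixing all such webs, and a bilinear form $(\,,)_N$ defined by cutting the handlebody into balls. Definitions are given in Section 2.

**Theorem A.** *There is a unique basis $\mathbb B$ of $\mathrm{Sk}_N(\Sigma)$ such that:*

*(a) $\mathbb B$ and the webs span the same $\mathbb Z[v^{\pm1}]$-module, and every web has coefficients in $\mathbb N[v^{\pm1}]$;*

*(b) $\bar b=b$ for all $b\in\mathbb B$;*

*(c) $(b,b')_N\in\delta_{b,b'}+v\,\mathbb Q[[v]]$ for all $b,b'\in\mathbb B$.*

*This basis is preserved by the mapping class group of $\Sigma$, and*
$$b\,b'\in\bigoplus_{b''\in\mathbb B}\mathbb N[q^{\pm1}]\,b''\qquad\text{for all }b,b'\in\mathbb B .$$
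*It descends to an invariant basis of the $\mathrm{SL}_N$ skein algebra with structure constants in $\mathbb N[q^{\pm1/N}]$.*

To prove this we present $\Sigma$ as a square with $r$ bands running from its top side to its bottom side. Thus $r$ is the genus of the handlebody. A braid in the square can be closed along the bands, and we call the resulting links *upward*. They span a subalgebra $\mathrm{Sk}^{\uparrow}(\Sigma)$ of the HOMFLYPT skein algebra.

To the numbers $\mathbf n=(n_1,\dots,n_r)$ of strands in the bands we attach a stack $X_{\mathbf n}$. It classifies a vector space with two flags whose graded pieces are identified in the way the bands prescribe. Closures of braids generate an abelian category $\mathcal P_{\mathbf n}$ of mixed perverse sheaves on $X_{\mathbf n}$.

**Theorem B.** *There are bifunctors $\star\colon\mathcal P_{\mathbf n}\times\mathcal P_{\mathbf m}\to\mathcal P_{\mathbf n+\mathbf m}$, exact in each variable, such that the weight-graded Grothendieck ring of $\bigoplus_{\mathbf n}\mathcal P_{\mathbf n}$ is an integral form of $\mathrm{Sk}^\uparrow(\Sigma)$.*

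*For every $N$, the map $\mathrm{Sk}^\uparrow(\Sigma)\to\mathrm{Sk}_N(\Sigma)$ sends each simple object of weight zero either to zero or to an element of $\mathbb B$. Every element of $\mathbb B$ arises in this way, up to a power of $q$ and multiplication by invertible determinant curves.*

The same sheaves give a homology theory for arbitrary links.

**Theorem C.** *Fix a band presentation of $\Sigma$. Every framed oriented link $\mathcal L\subset\Sigma\times[0,1]$ has an invariant*
$$P_N(\mathcal L)\in\bigoplus_{b\in\mathbb B}\mathbb N[t^{\pm1},q^{\pm1}]\,b$$
*which records the weight-graded perverse cohomology of a complex of sheaves. At $t=-1$ it is the class of $\mathcal L$ in $\mathrm{Sk}_N(\Sigma)$. It is multiplicative under stacking: $P_N(\mathcal L\mathcal L')=P_N(\mathcal L)P_N(\mathcal L')$.*

### 1.2. A digression on positivity

The search for positive bases of quantized character varieties goes back to Fock and Goncharov [FG]. For the Kauffman bracket skein algebra, precise conjectures were made by Thurston [Th]. Mandel and Qin treated the bracelets basis using theta functions [MQ]. Queffelec treated the bands basis by showing that linear complexes of $\mathfrak{gl}_2$ foams are closed under stacking [Qu]. That is the result closest to ours, and Example 5.2 recovers it for surfaces with boundary.

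In higher rank, theta functions give positive bases of quantum cluster algebras attached to framed or decorated local systems [GHKK, DM, GS]. To our knowledge, for $N\geq3$ and general $\Sigma$, neither a positive basis of the skein algebra itself nor an exact categorification of its product was known. A different link between skein algebras and moduli stacks comes from Hall algebras [CS, Ha]. Our product is not the Hall product of the stacks $X_{\mathbf n}$, which would use only $!$-pushforwards.

Several ingredients are borrowed.

- The stacks, their sheaves and the stratification in Lemma 3.1 are due to Lusztig, building on work of Bédard [Lu2].
- The characterization of a basis by (b) and (c) follows Kashiwara and Lusztig [Lu3].
- The form $(\,,)_N$ is of Turaev–Viro type. For $N=2$, compare [BFK, HRW].
- Lemma 4.3 adapts an argument of Mirković recorded in [AB]. The last step in the proof of Theorem 4.2 is in the spirit of [BY].
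- Replacing downward strands by complementary exterior powers is standard in skew Howe duality [CKM, Ca].

### 1.3. Future outlook

We leave the following questions open.

- **Closed surfaces and other groups.** Our construction needs a boundary, and it uses Schur–Weyl duality.
- **The full HOMFLYPT skein algebra.** Theorem B gives a positive basis of the upward subalgebra which does not depend on $N$. We do not know whether all of $\mathbb B$ stabilizes as $N\to\infty$.
- **Comparison of homologies.** The basis $\mathbb B$ is independent of the band presentation, but we do not prove this for $P_N$. We also do not compare $P_N$ with the homologies of [APS, RT], or construct associativity constraints for $\star$.

### 1.4. Conventions

We put $\mathbb A=\mathbb Z[q^{\pm1}]$ and $\mathbb K=\mathbb Q(q)\subset\mathbb Q((q))$. We order $\mathbb K$ by the sign of the lowest coefficient. Diagrams are read from bottom to top, and in a product $xy$ the factor $x$ lies above $y$. Theorem A is trivial for the disc, so we assume $r\geq1$.

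## 2. Links and webs in handlebodies

### 2.1. Recollections on webs

A *web* is an embedded oriented trivalent graph, possibly with circle components. Its edges have positive integer labels, and each vertex either merges $k$ and $l$ into $k+l$ or splits $k+l$ into $k$ and $l$. Edges labeled $0$ are erased.

A web on the sphere has an evaluation in $\mathbb N[v^{\pm1}]$ [MOY]. It is invariant under reflection, reversal of orientation and $v\mapsto v^{-1}$, and it vanishes if some label exceeds $N$. A circle labeled $1$ evaluates to $(v^N-v^{-N})/(v-v^{-1})$.

A linear combination of webs in a disc is declared to be zero if all its closures evaluate to zero. The resulting pivotal category $\mathrm{Web}_N$ is the category of $U_v(\mathfrak{gl}_N)$-modules which are tensor products of exterior powers and their duals [CKM, QS]. Its additive idempotent completion is semisimple.

The space $\mathrm{Sk}_N(\Sigma)$ is the $\mathbb K$-span of webs on $\Sigma$ modulo isotopy and these local relations. It is graded by $H_1(\Sigma)$. The *bar involution* fixes webs and sends $q$ to $q^{-1}$.

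A positive or negative crossing of upward strands labeled $k$ and $l$ stands for
$$\sum_{s=0}^{\min(k,l)}q^{\pm s}W_s, \tag{2-1}$$
where $W_s$ is the two-rung ladder $(k,l)\to(k+l-s,s)\to(l,k)$. This makes $\mathrm{Web}_N$ a ribbon category, so stacking makes $\mathrm{Sk}_N(\Sigma)$ an algebra. Webs with crossings are called *knotted webs*.

For $k=l=1$, the positive crossing $T$ satisfies $T-T^{-1}=q-q^{-1}$, and a positive kink equals $-v^N$. Thus the HOMFLYPT skein algebra over $\mathbb K[a^{\pm1}]$ maps to $\mathrm{Sk}_N(\Sigma)$ under $a\mapsto-v^N$.

We need two standard properties of strands labeled $N$.

- **(D1)** A crossing of an $N$-strand with a $k$-strand equals $q^{\pm k}$ times the ladder with one rung, labeled $N-k$. So changing such a crossing costs a power of $q$, and so does smoothing a crossing of two $N$-strands.
- **(D2)** The web $\uparrow_N\downarrow_k\,\to\,\uparrow_{N-k}\,\to\,\uparrow_N\downarrow_k$ and its mirror image are identities. A contractible $N$-circle equals $1$.

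To obtain the $\mathrm{SL}_N$ skein algebra, multiply (2-1) by $q^{\mp kl/N}$. Then the $N$-labeled curves become central, and we set them equal to $1$. A contractible circle has the value $(-1)^{N-1}[N]_q$, as in [Si]. For $N=2$ this gives the Kauffman bracket skein algebra with $A=q^{1/2}$.

### 2.2. A bilinear form

Choose disjoint arcs $\alpha$ which cut $\Sigma$ into discs. The discs $\alpha\times[0,1]$ then cut $\Sigma\times[0,1]$ into balls. Given webs $W$ and $W'$, draw $W$ on $\Sigma\times\{1\}$, and draw $W'$ with reversed orientation on $\Sigma\times\{0\}$.

The boundary of each cutting disc now carries labeled points. Choose a basis $f_i$ of the space of webs in that disc, and let $f^i$ be the dual basis for the evaluation pairing. Insert $\sum_i f_i\otimes f^i$ on the two sides of the disc. Each ball then has a closed web on its boundary sphere. We define $(W,W')_N$ to be the resulting sum of products of evaluations.

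**Lemma 2.1.** *This defines a bilinear form on $\mathrm{Sk}_N(\Sigma)$ which does not depend on the arcs.*

*Proof.* A piece of web pushed across a cutting disc acts on its two sides by adjoint maps, so the sum is invariant under isotopy. Local relations can be applied away from the arcs.

Adding an arc cuts one sphere into two. This does not change the sum, because $\langle x,y\rangle=\sum_i\langle x,f_i\rangle\langle f^i,y\rangle$. Any two minimal systems of arcs are related by arc slides, and a slide is achieved by adding one arc and removing another. ∎

### 2.3. An Alexander theorem

A *band presentation* of $\Sigma$ is a square with $r$ untwisted bands, each joining the top side to the bottom side. It is given by two total orders on the set of bands: the order $\sigma$ along the top and the order $\tau$ along the bottom.

Every $\Sigma$ other than the disc has one. A single band gives the annulus, $2g$ bands with opposite orders give the surface of genus $g$ with one boundary circle, and doubling a band adds a boundary circle. We fix a presentation from now on.

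Given an object $Y_e$ of $\mathrm{Web}_N$ for each band $e$, let $Y_\sigma$ and $Y_\tau$ be their tensor products in the two orders. A morphism $h\colon Y_\tau\to Y_\sigma$ has a closure $\mathrm{cl}(h)\in\mathrm{Sk}_N(\Sigma)$. Closures span the skein algebra, and the relations between them come from moving a morphism through a band. Semisimplicity therefore gives the usual spin network decomposition
$$\mathrm{Sk}_N(\Sigma)\cong\bigoplus_{(\lambda_e)}\mathrm{Hom}\Big(\textstyle\bigotimes^{\tau}_eV_{\lambda_e},\ \bigotimes^{\sigma}_eV_{\lambda_e}\Big), \tag{2-2}$$
where the $V_{\lambda_e}$ run over the simple modules. A knotted web is *upward* if it is the closure of a diagram in which all edges point up.

Let $D_e$ be the closure of one $N$-strand through the band $e$. By (D2) it is invertible, with inverse the reversed curve. By (D1) it commutes with every homogeneous element up to a power of $q$. We write $D^m=D_1^{m_1}\cdots D_r^{m_r}$ for $m\in\mathbb Z^r$.

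By (D1), for each web $W$ we have $D_eW=q^jW'$, where $W'$ is a web and $j$ is an intersection number depending only on the homology class of $W$. Define a linear operator $\mathsf D_e$ by $\mathsf D_eW=q^{-j}D_eW$.

**Lemma 2.2.** *The operators $\mathsf D_e^{\pm1}$ send webs to webs, commute with the bar involution and with each other, and preserve $(\,,)_N$.*

*Proof.* The first two claims follow from the definition, applied also to the reversed curve. On a homogeneous component, $\mathsf D_e\mathsf D_f$ and $\mathsf D_f\mathsf D_e$ agree up to a power of $q$. This power is $1$, since both commute with the bar involution.

To compute $(\mathsf D_eW,\mathsf D_eW')_N$, cut across the bands and let the $N$-strand run along one side of its band. The two new points on the cutting disc are adjacent. So dual bases are obtained from the old ones by adding an $N$-labeled arc. Each web on the sphere then acquires an overlaid simple closed $N$-curve, with its crossings replaced by rungs. Intersection numbers on the sphere vanish, so (D1) and (D2) show that the evaluation is unchanged. ∎

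Now let $W$ be any knotted web. Isotope it so that it consists of parallel strands in the bands and is generic for the height in the square. We also require that all edges at a vertex point up. After adding zigzags, its downward parts are arcs, each running from a cap to a cup.

Form an upward knotted web $W^\uparrow$ as follows.

1. Reverse each downward arc and change its label from $k$ to $N-k$.
2. Turn each cap into a merge with an outgoing $N$-edge, and each cup into a split with an incoming $N$-edge.
3. Join these $N$-edges in pairs by upward paths lying above the rest of the diagram. We call these the *connecting paths*.

**Lemma 2.3.** *We have $W^\uparrow=q^jD^mW$ for some $j\in\mathbb Z$ and $m\in\mathbb N^r$. If $W$ has no crossings, then $\mathsf D^mW$ equals an upward web without crossings.*

*Proof.* Shrink each relabeled arc by sliding its upper vertex down along it. This drags the incoming $k$-edge along the original downward arc, and the outgoing $N$-edge parallel to it.

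Around the shrunken edge we see either the ladder of (D1) or the web of (D2), according to whether the two $k$-edges lie on opposite sides or on the same side. Up to a power of $q$, we may replace it by a $k$-strand and an $N$-strand, crossing in the first case and disjoint in the second.

The result is $W$ together with an upward link labeled $N$. By (D1), up to powers of $q$ this link can be lifted above $W$ and then replaced by some $D^m$.

If $W$ has no crossings, then every crossing of $W^\uparrow$ involves an $N$-strand and can be replaced by a rung. So $\mathsf D^mW$ is a power of $q$ times an upward web. Both elements are bar invariant, so they are equal. ∎

### 2.4. From Hecke algebras to skein algebras

Let $\mathbf n\in\mathbb N^r$, let $n=\sum_e n_e$, and let $H$ be the Hecke algebra over $\mathbb K$ on $n$ strands. It has the basis of positive permutation braids $T_w$. Let $*$ be the linear anti-involution $T_w\mapsto T_{w^{-1}}$, which reflects webs in a horizontal line. Put $\mathrm{tr}(T_w)=\delta_{w,1}$. The $T_w$ are orthonormal for the form $\mathrm{tr}(h^*h')$.

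The Hecke algebra $H_{\mathbf n}$ of $S_{\mathbf n}=\prod_eS_{n_e}$ embeds in $H$ in two ways, with blocks ordered by $\sigma$ or by $\tau$. We use the first for left multiplication and the second for right multiplication. Set
$$\overline H_{\mathbf n}=H/\operatorname{span}\{xh-hx\mid x\in H_{\mathbf n},\,h\in H\},\qquad \Omega(h)=\sum_{w\in S_{\mathbf n}}T_whT_{w^{-1}} .$$
Since $T_w$ and $T_{w^{-1}}$ are dual bases of a symmetric algebra, $\Omega$ kills all $xh-hx$. Hence
$$(h,h')=\mathrm{tr}\big(h^*\,\Omega(h')\big)$$
is a symmetric form on $\overline H_{\mathbf n}$.

For each tuple $\lambda=(\lambda_e)$ of partitions of the $n_e$, choose a primitive idempotent $p_\lambda=p_\lambda^*\in H_{\mathbf n}$ of that type, for instance a seminormal one. Then $\overline H_{\mathbf n}\cong\bigoplus_\lambda p_\lambda Hp_\lambda$. Splitting further by the blocks $\mu$ of $H$ gives
$$\overline H_{\mathbf n}=\bigoplus_{\lambda,\mu}\overline H_{\lambda,\mu}. \tag{2-3}$$
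A summand is nonzero only if $\lambda_e\subset\mu$ for all $e$. Let $J_N$ be the sum of the summands for which $\mu$ has more than $N$ rows.

**Lemma 2.4.** *The form $(\,,)$ is positive definite, and (2-3) is an orthogonal decomposition. The kernel of $\mathrm{cl}\colon\overline H_{\mathbf n}\to\mathrm{Sk}_N(\Sigma)$ is $J_N$. The other summands are orthogonal for $(\,,)_N$ as well, and on each of them $(\,,)_N$ is $(\,,)$ times a scalar in $1+q\mathbb Z[[q]]$.*

*Proof.* The description of the kernel follows from (2-2) and Schur–Weyl duality. Let $h\in p_\lambda Hp_\lambda$ and $h'\in p_{\lambda'}Hp_{\lambda'}$. Schur orthogonality in $H_{\mathbf n}$ gives
$$(h,h')=\delta_{\lambda,\lambda'}\,\mathrm{tr}(h^*h')/\mathrm{tr}(p_\lambda).$$
Since $\mathrm{tr}(p_\lambda)=\mathrm{tr}(p_\lambda^*p_\lambda)>0$, the first claim follows.

Now assume that all partitions have at most $N$ rows, and let $\mathrm{tr}_N$ be the trace of $\mathrm{Web}_N$. Cut across the bands. The part of the web space of the cutting discs which survives the idempotents is zero unless $\lambda=\lambda'$. In that case it is spanned by $p_\lambda$, with dual vector $p_\lambda/\mathrm{tr}_N(p_\lambda)$. Hence
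$$(\mathrm{cl}\,h,\mathrm{cl}\,h')_N=\delta_{\lambda,\lambda'}\,\mathrm{tr}_N(h^*h')/\mathrm{tr}_N(p_\lambda).$$
By the hook-content formula, on the block $\mu$ we have
$$\mathrm{tr}_N=\Big(\frac{v^{1-N}}{1-v^2}\Big)^{n}z(\mu)\,\mathrm{tr},\qquad z(\mu)=\prod_{\square\in\mu}\big(1-v^{2(N+c(\square))}\big),$$
where $c(\square)$ is the content of a box. So the ratio of the two forms is $z(\mu)/\prod_ez(\lambda_e)$. It lies in $1+q\mathbb Z[[q]]$, because $N+c(\square)>0$ for every box. ∎

Taking $N$ large shows that closure identifies $\bigoplus_{\mathbf n}\overline H_{\mathbf n}$ with $\mathrm{Sk}^\uparrow(\Sigma)$, the $\mathbb K$-span of the upward links in the HOMFLYPT skein algebra. The product is
$$\mathrm{cl}(h)\,\mathrm{cl}(h')=\mathrm{cl}\big(\beta\,(h\otimes h')\,\beta'\big). \tag{2-4}$$
Here the strands of $h$ run to the left of those of $h'$ in every band, and $\beta,\beta'$ are the shuffle braids which sort them. The strands of $h$ always pass over those of $h'$. Therefore **$\beta$ is positive and $\beta'$ is negative**.

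## 3. Braids in handlebodies and parabolic character sheaves

### 3.1. A reminder on the Hecke category

We use mixed $\ell$-adic complexes on quotient stacks over a finite field [BBD, BL], and we enlarge the field whenever convenient. *Geometric* statements refer to the algebraic closure. A *twist* is a tensor product with a one-dimensional Frobenius module.

If $f$ is smooth of relative dimension $d$, then $f^\dagger=f^*[d](d/2)$ is $t$-exact and preserves weights. If $f$ is affine, then $f_*$ preserves ${}^pD^{\leq0}$ and $f_!$ preserves ${}^pD^{\geq0}$. If $f$ is an affine immersion, both are $t$-exact [BBD, §4.1].

Each category below consists of the complexes whose geometric composition factors lie in a given finite set of simple perverse sheaves. We equip these with structures of weight zero. Let $K$ be the free $\mathbb A$-module on them, and put
$$[\mathcal F]=\sum_{i,j}(-1)^iq^j\,[\mathrm{gr}^W_j\,{}^pH^i\mathcal F]\in K,$$
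where the brackets on the right count ge|ometric composition factors.

The ordinary Grothendieck group is free over the ring of mixed Frobenius modules, and $K$ is its base change along the map recording weights. So our functors induce $\mathbb A$-linear maps on $K$. The two kinds of positivity in Theorem A come from the following observation:

> A perverse sheaf has coefficients in $\mathbb N[q^{\pm1}]$. A pure complex of weight zero has coefficients in $\mathbb N[v^{\pm1}]$.

For compositions $\mathbf k,\mathbf l$ of $n$, let $\mathcal H(\mathbf k,\mathbf l)$ be the derived category of the stack $P_{\mathbf l}\backslash\mathrm{GL}_n/P_{\mathbf k}$ of vector spaces with two flags. These categories have convolution and juxtaposition products. They assign a complex to every upward knotted web in the square. We recall the following standard facts, see [KL, WW].

**(H1)** Crossingless upward webs give self-dual pure complexes of weight zero, and their classes span $K$ over $\mathbb A$. Passing from these classes to $\mathrm{Web}_N$ is well defined and respects both products. For complete flags, $\mathbb K\otimes K=H$. If $\Delta_w$ and $\nabla_w$ are the $!$- and $*$-extensions from a Bruhat cell, then $[\nabla_w]=T_w$, and $\Delta_{w^{-1}}$ is inverse to $\nabla_w$.

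**(H2)** A positive, respectively negative, crossing of $k$ and $l$ is the $*$-, respectively $!$-, extension from the locus of transverse subspaces. It is perverse, with class (2-1). Crossings satisfy the braid relations, and merges and splits slide through them. A merge or split absorbs a positive or negative crossing of its two legs at the cost of a twist and the shift $[\pm kl]$.

**(H3)** The kernel of the map from $K$ to $\mathrm{Web}_N$ is spanned by simple objects. For complete flags these are the $\mathrm{IC}_w$ such that $w$ has a decreasing subsequence of length $N+1$.

Let $\mathcal I_N$ consist of the complexes whose composition factors lie in this kernel. A product of simple objects is pure, so nothing cancels in its class. Hence $\mathcal I_N$ is an ideal for both products.

### 3.2. The closure functor

Let $X_{\mathbf n}=X_{\mathbf n}^{\sigma,\tau}$ be the stack which classifies:

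- a vector space $E_e$ of dimension $n_e$ for each band $e$;
- a vector space $V$ with two flags $F$ and $F'$;
- identifications of the successive quotients of $F$ with the $E_e$ in the order $\sigma$, and of those of $F'$ with the $E_e$ in the order $\tau$.

Put $G=\mathrm{GL}(\bigoplus_eE_e)$ and $L=\prod_e\mathrm{GL}(E_e)$. Let $U_\sigma$ and $U_\tau$ be the groups of block unitriangular matrices for the two orders. Then
$$X_{\mathbf n}=\big[G\big/(U_\sigma\times U_\tau)\rtimes L\big],$$
where $U_\sigma$ acts on the left, $U_\tau$ on the right, and $L$ by conjugation.

Choose a composition $\mathbf k_e$ of each $n_e$. Let $Y$ be the stack of points of $X_{\mathbf n}$ together with a flag of type $\mathbf k_e$ in each $E_e$. These flags refine both $F$ and $F'$, so we get maps
$$P_{\mathbf k_\sigma}\backslash\mathrm{GL}_n/P_{\mathbf k_\tau}\xleftarrow{\ \rho\ }Y\xrightarrow{\ \pi\ }X_{\mathbf n},$$
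with $\rho$ smooth and $\pi$ proper. Define
$$\mathrm{cl}=\pi_*\rho^\dagger .$$
This functor preserves purity and commutes with Verdier duality.

For $h\in\mathcal H(\mathbf k_\tau,\mathbf l_\sigma)$ and a tuple $g$ of objects $g_e\in\mathcal H(\mathbf l_e,\mathbf k_e)$, we have
$$\mathrm{cl}(g\circ h)\cong\mathrm{cl}(h\circ g). \tag{3-1}$$
Indeed, consider the stack of points of $X_{\mathbf n}$ with two flags in each $E_e$. By base change, both sides are obtained by pulling $h\boxtimes g$ back to this stack and pushing forward.

In particular, any closure is geometrically a summand of a shifted closure with complete flags. To see this, split all strands completely, move the merges through the bands, and remove the digons.

Let $\mathbb B_{\mathbf n}$ be the set of simple perverse sheaves which occur geometrically in the semisimple complexes $\mathrm{cl}(\mathrm{IC}_w)$, for $w\in S_n$. These are the unipotent parabolic character sheaves. Let $\mathcal D(X_{\mathbf n})$ be the category of complexes with composition factors in $\mathbb B_{\mathbf n}$. Geometrically, it is the thick subcategory generated by closures. We write $\mathcal P_{\mathbf n}$ for its heart and $K(X_{\mathbf n})=\mathbb A\mathbb B_{\mathbf n}$.

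These definitions also make sense for several squares, with one space $V$ for each square and each band joining some top side to some bottom side. For example, $X_{\mathbf n}\times X_{\mathbf m}$ is of this form.

### 3.3. The Grothendieck group

**Lemma 3.1.** *The closures of crossingless upward webs span $K(X_{\mathbf n})$ over $\mathbb A$.*

*Proof.* By (H1) it suffices to show that closures of arbitrary objects span. We prove this for stacks $X$ with any number of squares $s$, by induction on $\sum_s(\dim V_s)^2$. Bands of dimension zero are discarded.

Suppose first that every flag has a single step. Then $X$ is a product of adjoint quotients $\mathrm{GL}_m/\mathrm{GL}_m$. The unipotent character sheaves of $\mathrm{GL}_m$ are the summands of the Grothendieck–Springer sheaf, and they correspond to the irreducible representations of $S_m$ [Lu1]. Closures of identities correspond to Young permutation modules, and these span the representation ring over $\mathbb Z$.

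Otherwise, stratify $X$ by the relative position $w$ of the flags $F,F'$ in all the squares. On a stratum $X_w$, each flag induces a flag on the graded pieces of the other. So every $E_e$ acquires two flags, one from each end of its band. Their graded pieces are matched by the canonical isomorphisms
$$E_{ij}:=\mathrm{gr}^{F'}_j\mathrm{gr}^F_iV\cong\mathrm{gr}^F_i\mathrm{gr}^{F'}_jV .$$
This defines a map $X_w\to X'_w$, where the squares of $X'_w$ are the old bands and its bands carry the $E_{ij}$.

The stabilizer of $(F,F')$ surjects onto the automorphism group of the induced data, and the kernel is the intersection of the two unipotent radicals. So $X_w\to X'_w$ is a gerbe for a connected unipotent group, and it identifies the derived categories. Let $j_{w!}$ be the resulting extension by zero from $X'_w$ to $X$. Since some flag has more than one step, the induction hypothesis applies to $X'_w$.

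Fix types of flags in the $E_{ij}$, and let $h$ be an object of the corresponding Hecke category for $X'_w$. Up to shift and twist,
$$j_{w!}\,\mathrm{cl}(h)\cong\mathrm{cl}(\Delta\circ h). \tag{3-2}$$
Here $\Delta$ is the extension by zero of the constant sheaf on one orbit of pairs of refined flags. This orbit consists of the pairs for which $F,F'$ are in position $w$ and both refinements are induced by one system of flags in the $E_{ij}$. To verify (3-2), note that both sides are the $!$-pushforward of the pullback of $h$ to the stack of points of $X_w$ with flags in the $E_{ij}$.

For complete flags, every standard object has the form $\Delta_x\circ\Delta\circ\Delta_y$ with $x,y$ in the Weyl group of $L$. By (3-1), its closure is of the form (3-2). Hence restriction to $X_w$ maps $\mathcal D(X)$ into $\mathcal D(X'_w)$. By (3-2), the functor $j_{w!}$ maps $\mathcal D(X'_w)$ into $\mathcal D(X)$. Thus $K(X)=\sum_wj_{w!}K(X'_w)$, and we conclude by induction and (3-2). ∎

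**Proposition 3.2.** *Closure induces an isomorphism $\overline H_{\mathbf n}\cong\mathbb K\otimes K(X_{\mathbf n})$. Under this isomorphism:*

*(a) every $b\in\mathbb B_{\mathbf n}$ is bar invariant;*

*(b) $(b,b')\in\delta_{b,b'}+q\mathbb Z[[q]]$ for all $b,b'\in\mathbb B_{\mathbf n}$;*

*(c) $J_N$ is spanned by a subset of $\mathbb B_{\mathbf n}$.*

*Proof.* The map is well defined by (3-1). It is surjective by Lemma 3.1, since over $\mathbb K$ digons can be inserted to reduce to complete flags. The same reduction shows that the two meanings of $\mathrm{cl}$ agree on all upward webs.

Verdier duality fixes closures of webs, so it induces the bar involution. It also permutes $\mathbb B_{\mathbf n}$. By Lemma 3.1 it becomes the identity at $v=1$, so this permutation is trivial. This proves (a).

For $\mathcal F,\mathcal G\in\mathcal D(X_{\mathbf n})$, use geometric Ext groups to define
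$$\{\mathcal F,\mathcal G\}=\sum_{i,j}(-1)^iq^j\dim\mathrm{gr}^W_j\mathrm{Ext}^i(\mathcal F,\mathcal G).$$
For simple objects of weight zero, $\mathrm{Ext}^i$ vanishes if $i<0$ and has weights at least $i$. So the sum converges in $\mathbb Z((q))$, and $\{b,b'\}\in\delta_{b,b'}+q\mathbb Z[[q]]$.

Now take complete flags, and let $\mathrm{cl}^R$ be the right adjoint of $\mathrm{cl}$. We compute $\mathrm{cl}^R\mathrm{cl}(h)$ by the usual Mackey argument. Stratify $Y\times_{X_{\mathbf n}}Y$ by the relative position $w\in S_{\mathbf n}$ of the two systems of flags. The stratum for $w$ is $[G/(U_\sigma\times U_\tau)\rtimes B_w]$, where $B_w\subset L$ is the intersection of two Borel subgroups in position $w$.

Replacing the diagonal $B_w$ by $B_w\times B_w$ gives the correspondence for $h\mapsto\nabla_w\circ h\circ\nabla_{w^{-1}}$, with the same shift. The map between the two correspondences is a bundle with fiber $B_w$, which has the cohomology of $\mathbb G_m^n$. Therefore $\mathrm{cl}^R\mathrm{cl}(h)$ is an iterated extension of the complexes
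$$H^i(\mathbb G_m^n)[-i]\otimes\big(\nabla_w\circ h\circ\nabla_{w^{-1}}\big),\qquad w\in S_{\mathbf n},\quad 0\le i\le n. \tag{3-3}$$
Its class is $(1-q^2)^n\,\Omega(h)$.

In the Hecke category we have $\mathrm{Ext}^\bullet(\Delta_x,\nabla_y)=\delta_{x,y}H^\bullet(B\mathbb G_m^n)$, which contributes a factor $(1-q^2)^{-n}$. Altogether,
$$\{\mathrm{cl}\,h,\mathrm{cl}\,h'\}=(\bar h,h').$$
The form $(\,,)$ is nondegenerate by Lemma 2.4. So closure is injective on $\overline H_{\mathbf n}$, and (b) follows.

Finally, $J_N$ is spanned by the classes $\mathrm{cl}(\mathrm{IC}_w)$ with $\mathrm{IC}_w\in\mathcal I_N$. It suffices to show that every simple summand $b$ of such a complex lies in $J_N$. By (3-3), the complex $\mathrm{cl}^R\mathrm{cl}(\mathrm{IC}_w)$ lies in $\mathcal I_N$, and hence so does $\mathrm{cl}^R(b)$.

Write the class of $b$ as $\mathrm{cl}(h)$ with $h\in H$. Then $\Omega(h)$ lies in the blocks of $H$ with more than $N$ rows. So $b$ is orthogonal to every summand of (2-3) outside $J_N$, and Lemma 2.4 gives $b\in J_N$. ∎

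## 4. The stacking product

### 4.1. Radon transforms

Let $\sigma'$ be another order on the bands. Consider the maps
$$X^{\sigma,\tau}\xleftarrow{\ g\ }\big[G\big/((U_\sigma\cap U_{\sigma'})\times U_\tau)\rtimes L\big]\xrightarrow{\ f\ }X^{\sigma',\tau}.$$
Both are bundles of affine spaces of the same dimension. Put
$$R^!_{\sigma'\sigma}=f_!g^\dagger,\qquad R^*_{\sigma'\sigma}=f_*g^\dagger .$$
Define $S^!_{\tau'\tau}$ and $S^*_{\tau'\tau}$ in the same way, by changing the order along the bottom. We record four formal properties, which hold for $S$ as well as for $R$.

- $R^!_{\sigma'\sigma}$ is left adjoint to $R^*_{\sigma\sigma'}$.
- $R^!$ preserves ${}^pD^{\geq0}$, and $R^*$ preserves ${}^pD^{\leq0}$.
- $R^!$ commutes with $S^!$, by base change.
- If no pair of bands is inverted both from $\sigma$ to $\sigma'$ and from $\sigma'$ to $\sigma''$, then $R^!_{\sigma''\sigma'}R^!_{\sigma'\sigma}\cong R^!_{\sigma''\sigma}$, and likewise for $R^*$.

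The last property is again base change. Under its hypothesis, $U_{\sigma'}$ is the product of $U_{\sigma'}\cap U_\sigma$ and $U_{\sigma'}\cap U_{\sigma''}$, and these two subgroups meet in $U_\sigma\cap U_{\sigma''}$.

**Lemma 4.1.** *Let $\beta^{\pm}$ be the positive and negative permutation braids which reorder the bands from $\sigma$ to $\sigma'$. Then*
$$R^*_{\sigma'\sigma}\,\mathrm{cl}(h)\cong\mathrm{cl}(\beta^+\circ h),\qquad R^!_{\sigma'\sigma}\,\mathrm{cl}(h)\cong\mathrm{cl}(\beta^-\circ h).$$
*On the categories $\mathcal D$, the functors $R^!_{\sigma'\sigma}$ and $R^*_{\sigma\sigma'}$ are inverse equivalences. The analogous statements hold for $S$. Moreover, $R^*$ commutes with $S^!$ on the categories $\mathcal D$.*

*Proof.* The correspondence defining $R$ has counterparts on $Y$ and on the stack of pairs of refined flags. They are obtained by replacing the diagonal $L$ first by a parabolic subgroup $Q\subset L$ and then by $Q\times Q$. The squares relating these three correspondences are cartesian. On the stack of pairs of flags, the two transforms are convolution with $\beta^{\pm}$.

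Smooth pullback and proper pushforward commute with the transforms, compatibly with the units and counits of adjunction. This gives the two formulas, so the transforms preserve $\mathcal D$.

It also shows that the unit and counit are isomorphisms on closures with complete flags, because they are isomorphisms in the Hecke category by (H1). Such closures generate $\mathcal D$ geometrically as a thick subcategory. Hence the unit and counit are isomorphisms on all of $\mathcal D$.

Finally, $S^!$ commutes with the equivalences $R^!$, and therefore with their inverses $R^*$. ∎

### 4.2. Exactness

Let $A=\bigoplus_eA_e$ and $B=\bigoplus_eB_e$ have dimension vectors $\mathbf n$ and $\mathbf m$, and let $E_e=A_e\oplus B_e$. Put
$$G=\mathrm{GL}(A\oplus B),\qquad L=\prod_e\mathrm{GL}(E_e),\qquad M=\prod_e\mathrm{GL}(A_e)\times\mathrm{GL}(B_e).$$
Regard the $A_e$ and $B_e$ as $2r$ separate bands. Numbering the original bands in the order $\sigma$, define three orders
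$$\sigma_0=(A_1,\dots,A_r,B_1,\dots,B_r),$$
$$\sigma_+=(A_1,B_1,\dots,A_r,B_r),\qquad\sigma_-=(B_1,A_1,\dots,B_r,A_r).$$
Define $\tau_0,\tau_+,\tau_-$ from $\tau$ in the same way. For $i,j\in\{0,+,-\}$, write
$$X^{ij}=\big[G\big/(U_{\sigma_i}\times U_{\tau_j})\rtimes M\big].$$
We index the Radon transforms between these stacks by the same symbols. Two more functors are needed.

*Juxtaposition.* Let $G_A\subset G$ be the stabilizer of $A$. Its image is a closed substack of $X^{00}$ which maps smoothly to $X_{\mathbf n}\times X_{\mathbf m}$. Let $\iota$ be smooth pullback to this substack, followed by extension by zero. This functor is $t$-exact, and base change gives
$$\iota(\mathrm{cl}\,h\boxtimes\mathrm{cl}\,h')\cong\mathrm{cl}(h\otimes h').$$

*Induction.* Let $MZ^+$ and $MZ^-$ be the parabolic subgroups of $L$ which stabilize the $A_e$ and the $B_e$, respectively, with unipotent radicals $Z^\pm$. Then $U_{\sigma_\pm}=U_\sigma Z^\pm$ and $U_{\tau_\pm}=U_\tau Z^\pm$. Let $\mathrm{Ind}$ be smooth pullback followed by proper pushforward along
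$$X^{++}\longleftarrow\big[G\big/(U_\sigma\times U_\tau)\rtimes MZ^+\big]\longrightarrow X_{\mathbf n+\mathbf m}.$$
By base change, $\mathrm{Ind}$ turns the closure of an object along the $2r$ bands into its closure along the $r$ bands.

Define
$$\Phi=\mathrm{Ind}\circ R^*_{+0}\circ S^!_{+0}\circ\iota,\qquad\mathcal F\star\mathcal G=\Phi(\mathcal F\boxtimes\mathcal G).$$
By Lemma 4.1, we have
$$\mathrm{cl}(h)\star\mathrm{cl}(h')\cong\mathrm{cl}\big(\beta\circ(h\otimes h')\circ\beta'\big), \tag{4-1}$$
with $\beta$ and $\beta'$ as in (2-4). So $\Phi$ preserves the categories $\mathcal D$. By Proposition 3.2, the bifunctor $\star$ induces the product of $\mathrm{Sk}^\uparrow(\Sigma)$ on Grothendieck groups.

**Theorem 4.2.** *The functor $\Phi\colon\mathcal D(X_{\mathbf n}\times X_{\mathbf m})\to\mathcal D(X_{\mathbf n+\mathbf m})$ is $t$-exact.*

In general, none of $\mathrm{Ind}$, $R^*$ and $S^!$ is $t$-exact. The proof compares three ways of shuffling the bands and rests on two lemmas. Fix a perverse sheaf $\mathcal E\in\mathcal D(X_{\mathbf n}\times X_{\mathbf m})$, and put
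$$\mathcal E^{ij}=R^*_{i0}\,S^!_{j0}\,\iota\mathcal E\qquad\text{for }i,j\in\{+,-\}.$$

**Lemma 4.3.** *Each $\mathcal E^{ij}$ is perverse.*

*Proof.* The order $\sigma_i$ agrees with $\sigma_0$ on the $A_e$, and also on the $B_e$. Hence $U_{\sigma_i}\cap G_A=U_{\sigma_i}\cap U_{\sigma_0}$. It follows that the multiplication map
$$U_{\sigma_i}\times^{\,U_{\sigma_i}\cap U_{\sigma_0}}G_A\longrightarrow G$$
is an immersion. It is also affine.

Since $\iota\mathcal E$ is supported on $G_A$, this is the map along which we push forward to compute $R^*_{i0}\iota\mathcal E$. So $R^*_{i0}\iota\mathcal E$ is perverse. The same argument shows that $S^!_{j0}\iota\mathcal E$ is perverse.

Now $\mathcal E^{ij}=R^*_{i0}(S^!_{j0}\iota\mathcal E)$ lies in ${}^pD^{\leq0}$. By Lemma 4.1 it is isomorphic to $S^!_{j0}(R^*_{i0}\iota\mathcal E)$, which lies in ${}^pD^{\geq0}$. ∎

**Lemma 4.4.** *The functor $\mathrm{Ind}\circ R^!_{+-}$ on $X^{-+}$ preserves ${}^pD^{\geq0}$. The functor $\mathrm{Ind}\circ S^*_{+-}$ on $X^{+-}$ preserves ${}^pD^{\leq0}$.*

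*Proof.* Consider the following subgroups of $G\times G$:
$$\Gamma=(U_\sigma Z^+\times U_\tau Z^+)\rtimes M,\qquad\Gamma_1=(U_\sigma\times U_\tau Z^+)\rtimes M,$$
$$\Gamma_2=(U_\sigma\times U_\tau)\rtimes MZ^+,\qquad\Gamma_0=(U_\sigma\times U_\tau)\rtimes M .$$
The functor $R^!_{+-}$ is a smooth pullback to $[G/\Gamma_1]$, followed by $!$-pushforward to $[G/\Gamma]=X^{++}$. Then $\mathrm{Ind}$ pulls back to $[G/\Gamma_2]$ and pushes forward.

We have $\Gamma_1\Gamma_2=\Gamma$ and $\Gamma_1\cap\Gamma_2=\Gamma_0$. So the fiber product of $[G/\Gamma_1]$ and $[G/\Gamma_2]$ over $[G/\Gamma]$ is $[G/\Gamma_0]$. By base change, $\mathrm{Ind}\circ R^!_{+-}$ is the $t$-exact pullback to $[G/\Gamma_0]$, followed by $!$-pushforward along
$$[G/\Gamma_0]\longrightarrow X_{\mathbf n+\mathbf m}.$$
This map is a bundle with fiber $L/M$, which is affine because $M$ is reductive. The first claim follows.

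For the second claim, exchange left and right, and use smooth base change for the $*$-pushforward. ∎

*Proof of Theorem 4.2.* Passing from $\sigma_0$ to $\sigma_+$ inverts only pairs $(A_f,B_e)$ with $e\neq f$. Passing from $\sigma_+$ to $\sigma_-$ inverts only the pairs $(A_e,B_e)$. Hence $R^*_{-0}\cong R^*_{-+}R^*_{+0}$, and likewise $S^!_{-0}\cong S^!_{-+}S^!_{+0}$.

By Lemma 4.1, it follows that
$$R^!_{+-}\mathcal E^{-+}\cong\mathcal E^{++}\cong S^*_{+-}\mathcal E^{+-}.$$
Apply $\mathrm{Ind}$. By Lemmas 4.3 and 4.4, the left side gives $\Phi\mathcal E\in{}^pD^{\geq0}$, and the right side gives $\Phi\mathcal E\in{}^pD^{\leq0}$. ∎

**Corollary 4.5.** *The set $\bigsqcup_{\mathbf n}\mathbb B_{\mathbf n}$ is a basis of $\mathrm{Sk}^\uparrow(\Sigma)$ with structure constants in $\mathbb N[q^{\pm1}]$.* ∎

**Example 4.6.** For the annulus, $\star$ is parabolic induction of character sheaves. The basis consists of the Schur functions, and the structure constants are the Littlewood–Richardson coefficients.

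For the torus with one hole, let $x$ and $y$ be the cores of the two bands. Then $x\star y$ and $y\star x$ are the closures of $\Delta_s$ and $\nabla_s$, in some order. Their classes are $\theta+q^{\mp1}z$, where $z$ is the curve of class $(1,1)$ and $\theta$ is the closure of the merge-split web.

## 5. Canonical bases and homology for links in handlebodies

### 5.1. The canonical basis

Let $\mathbb B^\uparrow\subset\mathrm{Sk}_N(\Sigma)$ be the image of those elements of $\bigsqcup_{\mathbf n}\mathbb B_{\mathbf n}$ which do not lie in $J_N$. By Lemma 2.4 and Proposition 3.2(c), these images are linearly independent. By Lemma 3.1, they form an $\mathbb A$-basis of the span of the upward webs. They are bar invariant, and their structure constants lie in $\mathbb N[q^{\pm1}]$.

**Lemma 5.1.** *For $b,b'\in\mathbb B^\uparrow$ we have $(b,b')_N\in\delta_{b,b'}+q\,\mathbb Q[[q]]$.*

*Proof.* Different homology classes are orthogonal, so we may fix $\mathbf n$ and work in $\overline H_{\mathbf n}$. Let $\mathcal O=\mathbb K\cap\mathbb Q[[q]]$ and $\Lambda=\mathcal O\,\mathbb B_{\mathbf n}$. By Proposition 3.2(b),
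$$\Lambda=\{x\mid(x,x)\in\mathcal O\}.$$
The form is positive definite, so the projections to the summands of (2-3) preserve $\Lambda$.

Write $b=b_1+b_2$ with $b_1\in J_N^\perp$ and $b_2\in J_N$. Then $b_2$ is an $\mathcal O$-linear combination of the basis elements $c\in J_N$. For each of these, $(b_2,c)=(b,c)\in q\mathcal O$. Hence $b_2\in q\Lambda$, and similarly for $b'$. By Lemma 2.4,
$$(b,b')_N\equiv(b_1,b_1')\equiv(b,b')\equiv\delta_{b,b'}\pmod{q\mathcal O}.\qquad∎$$

*Proof of Theorems A and B.* We use the following standard observation. Suppose that a linearly independent set satisfies (b) and (c), and that $x=\sum_bc_b\,b$ has coefficients in $\mathbb A$. Then
$$\bar x=x\ \text{ and }\ (x,x)_N\in1+q\,\mathbb Q[[q]]\quad\Longrightarrow\quad x=\pm b\ \text{ for some }b. \tag{5-1}$$
Indeed, the lowest term of $(x,x)_N$ shows that all $c_b$ lie in $\mathbb Z[q]$. Bar invariance makes them integers, and their squares add up to $1$.

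Let $b\in\mathbb B^\uparrow$. The element $D_e$ is the class of the constant perverse sheaf on $\mathrm{GL}_N/\mathrm{GL}_N$. So $\mathsf D_eb$ lies in $\mathbb N[q^{\pm1}]\,\mathbb B^\uparrow$ by Theorem 4.2. Lemma 2.2 and (5-1) then give $\mathsf D_eb\in\mathbb B^\uparrow$. Therefore
$$\mathbb B=\bigcup_{m\in\mathbb N^r}\mathsf D^{-m}\,\mathbb B^\uparrow$$
is a directed union of linearly independent sets. By Lemmas 2.2 and 5.1, it satisfies (b) and (c) and lies in the $\mathbb A$-span of the webs.

Let $W$ be any web. By Lemma 2.3, some $\mathsf D^mW$ is an upward web without crossings. This is the class of a pure complex of weight zero, so it lies in $\mathbb N[v^{\pm1}]\,\mathbb B^\uparrow$. Hence $W\in\mathbb N[v^{\pm1}]\,\mathbb B$. Thus $\mathbb B$ is a basis, and (a) holds.

By (5-1), any other basis satisfying (a)–(c) agrees with $\mathbb B$ up to signs. Every element of $\mathbb B$ occurs in some web, so (a) fixes the signs. The webs, the bar involution and the form do not depend on the band presentation. So neither does $\mathbb B$, and it is preserved by all orientation-preserving diffeomorphisms.

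Every element of $\mathbb B$ has the form $q^jD^{-m}b$ with $b\in\mathbb B^\uparrow$. A product of two such elements has the form $q^jD^{-m}bb'$ with $b,b'\in\mathbb B^\uparrow$. By Corollary 4.5, it lies in $\mathbb N[q^{\pm1}]\,\mathbb B$.

Finally, rescaling the crossings for $\mathrm{SL}_N$ multiplies each product of homogeneous elements by a power of $q^{1/N}$. It turns multiplication by $D_e$ into the operator $\mathsf D_e$. By Lemma 2.3 and (D1), every $N$-labeled curve becomes a monomial in the $D_e^{\pm1}$. The operators $\mathsf D_e$ generate an action of $\mathbb Z^r$ on $\mathbb B$, which is free because it translates homology classes. The orbits form the required basis of the $\mathrm{SL}_N$ skein algebra. This proves Theorem A.

Theorem B follows from Proposition 3.2, Theorem 4.2, formula (4-1) and the definition of $\mathbb B$. ∎

**Example 5.2.** For $\mathrm{SL}_2$ we obtain the bands basis of [Th, Qu]. Its elements are multicurves without contractible components, in which each family of $k$ parallel curves is replaced by one curve colored by $\mathrm{Sym}^k$.

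To check this, erase the edges labeled $2$. On webs of equal homology class, this turns $(\,,)_2$ into its Temperley–Lieb analog. Take multicurves $c,c'$ which meet the cutting arcs minimally. Suppose that the disc over the arc $\alpha$ has $2k_\alpha$ marked points. The inverse Gram matrix of its crossingless matchings is $v^{k_\alpha}(\mathrm{Id}+O(v))$.

Every circle on a sphere contributes $v^{-1}+v$ and contains at least two of the $2\sum_\alpha k_\alpha$ segments of $c\sqcup c'$. So $(c,c')_2\in\mathbb Z[[v]]$. Its constant term counts the systems of matchings for which every circle has exactly two segments. In such a system, matched components cross the same sequence of arcs and are therefore parallel.

Thus the constant term is the product, over isotopy classes of curves, of the number of crossingless matchings of the components in that class. This number is the dimension of a space of $\mathrm{SL}_2$-invariants. Orthogonality of characters now gives (c) for the bands basis. Properties (a) and (b) are clear, so (5-1) identifies the two bases.

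### 5.2. Link homology

For $\mathcal F\in\mathcal D(X_{\mathbf n})$, put
$$P(\mathcal F)=\sum_it^i\,[{}^pH^i\mathcal F]\in\mathrm{Sk}_N(\Sigma)[t^{\pm1}].$$
The coefficient of $t^iq^jb$ is the dimension of the geometric multiplicity space $\mathrm{Hom}(b,\mathrm{gr}^W_j\,{}^pH^i\mathcal F)$. Theorem 4.2 and the Künneth formula for $\boxtimes$ give
$$P(\mathcal F\star\mathcal G)=P(\mathcal F)P(\mathcal G). \tag{5-2}$$
For an upward knotted web $W$, let $P(W)$ be the value of $P$ on the closure of its complex. We write $P\approx P'$ if $P'=q^jD^mP$ for some $j\in\mathbb Z$ and $m\in\mathbb Z^r$.

**Lemma 5.3.** *Up to $\approx$, the polynomial $P(\mathcal L^\uparrow)$ depends only on the framed isotopy class of the link $\mathcal L$.*

*Proof.* We first treat the $N$-strands. By purity and Proposition 3.2(c), the composition factors of the closure of an object of $\mathcal I_N$ lie in $J_N$. So $P$ is unchanged if we replace part of a diagram by a complex which is isomorphic to it modulo $\mathcal I_N$.

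A crossing involving an $N$-strand is perverse by (H2). By (D1), it has exactly one composition factor outside $\mathcal I_N$, namely a twist of the ladder with one rung. Up to $\approx$, we may therefore change such a crossing, replace it by a rung, or smooth a crossing of two $N$-strands. By (4-1) and (5-2), we may also add copies of the curves $D_e$.

Consider two choices of connecting paths, possibly together with closed upward $N$-curves. After adding copies of the $D_e$, they have the same number of $N$-strands in each band, and hence at each height of the square. Pull these strands to the right side of each band and of the square, and smooth the crossings among them. The two diagrams are now equal. So the choice of connecting paths does not matter. Closed downward components may simply be reversed and relabeled, as the zigzag move below shows.

By [Tu], applied in the square, two diagrams of isotopic links are related by the following moves.

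1. *Moving a crossing, cap or cup through a band.* This is (3-1), once we route the attached $N$-strand through the same band.
2. *Exchanging the heights of distant pieces, and braid-like second and third Reidemeister moves with any orientations.* These hold in the Hecke category, by (H2).
3. *Sliding a strand across a cap or cup.* This becomes a slide across a merge or split, together with a change of connecting paths.
4. *Straightening a zigzag.* A zigzag becomes a ladder with one rung, which we may replace by a crossing with an $N$-strand. That strand is then part of a connecting path or of a closed $N$-curve.
5. *Removing a crossing between the two legs of a cap or cup.* By (H2), this shifts the $t$-degree by $\pm(N-1)$, with sign determined by the sign of the crossing.

Only the last move changes the writhe. Diagrams of the same framed link have the same writhe, so the total shift in $t$ is zero. ∎

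*Proof of Theorem C.* By Lemma 2.3, the value of $P(\mathcal L^\uparrow)$ at $t=-1$ is $q^jD^m[\mathcal L]$ for some $j$ and $m$.

The class $[\mathcal L]$ is nonzero. Indeed, an embedding of the handlebody in $S^3$ sends it to a $\mathfrak{gl}_N$ link polynomial, whose value at $v=1$ is a power of $N$ up to sign. So $j$ and $m$ are uniquely determined, and we define
$$P_N(\mathcal L)=(q^jD^m)^{-1}P(\mathcal L^\uparrow).$$
This is the only representative of its $\approx$-class which specializes to $[\mathcal L]$. By Lemma 5.3, it is an invariant of the framed link. Its coefficients lie in $\mathbb N[t^{\pm1},q^{\pm1}]$, because the operators $\mathsf D_e$ permute $\mathbb B$.

We may compute $P_N(\mathcal L\mathcal L')$ by stacking $\mathcal L^\uparrow$ on $\mathcal L'^\uparrow$. Then (4-1) and (5-2) give $P_N(\mathcal L\mathcal L')\approx P_N(\mathcal L)P_N(\mathcal L')$. Both sides specialize to $[\mathcal L\mathcal L']$, so they are equal. ∎

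## References

[AB] S. Arkhipov, R. Bezrukavnikov, Perverse sheaves on affine flags and Langlands dual group, *Israel J. Math.* 170 (2009).

[APS] M. Asaeda, J. Przytycki, A. Sikora, Categorification of the Kauffman bracket skein module of $I$-bundles over surfaces, *Algebr. Geom. Topol.* 4 (2004).

[BBD] A. Beilinson, J. Bernstein, P. Deligne, Faisceaux pervers, *Astérisque* 100 (1982).

[BL] J. Bernstein, V. Lunts, *Equivariant sheaves and functors*, Lecture Notes in Math. 1578 (1994).

[BY] R. Bezrukavnikov, A. Yom Din, On parabolic restriction of perverse sheaves, *Publ. Res. Inst. Math. Sci.* 57 (2021).

[BFK] D. Bullock, C. Frohman, J. Kania-Bartoszyńska, The Yang–Mills measure in the Kauffman bracket skein module, *Comment. Math. Helv.* 78 (2003).

[Ca] S. Cautis, Clasp technology to knot homology via the affine Grassmannian, *Math. Ann.* 363 (2015).

[CKM] S. Cautis, J. Kamnitzer, S. Morrison, Webs and quantum skew Howe duality, *Math. Ann.* 360 (2014).

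[CS] B. Cooper, P. Samuelson, The Hall algebras of surfaces I, *J. Inst. Math. Jussieu* 19 (2020).

[DM] B. Davison, T. Mandel, Strong positivity for quantum theta bases of quantum cluster algebras, *Invent. Math.* 226 (2021).

[FG] V. Fock, A. Goncharov, Moduli spaces of local systems and higher Teichmüller theory, *Publ. Math. IHÉS* 103 (2006).

[GS] A. Goncharov, L. Shen, Quantum geometry of moduli spaces of local systems and representation theory, arXiv:1904.10491.

[GHKK] M. Gross, P. Hacking, S. Keel, M. Kontsevich, Canonical bases for cluster algebras, *J. Amer. Math. Soc.* 31 (2018).

[Ha] F. Haiden, Legendrian skein algebras and Hall algebras, *Math. Ann.* 381 (2021).

[HRW] M. Hogancamp, D. Rose, P. Wedrich, Bordered invariants from Khovanov homology, preprint (2024).

[Jo] V. Jones, Hecke algebra representations of braid groups and link polynomials, *Ann. of Math.* 126 (1987).

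[KL] D. Kazhdan, G. Lusztig, Representations of Coxeter groups and Hecke algebras, *Invent. Math.* 53 (1979); Schubert varieties and Poincaré duality, *Proc. Sympos. Pure Math.* 36 (1980).

[Kh] M. Khovanov, Triply-graded link homology and Hochschild homology of Soergel bimodules, *Internat. J. Math.* 18 (2007).

[Lu1] G. Lusztig, Character sheaves I–V, *Adv. Math.* (1985–1986).

[Lu2] G. Lusztig, Parabolic character sheaves I, *Mosc. Math. J.* 4 (2004).

[Lu3] G. Lusztig, *Introduction to quantum groups*, Birkhäuser (1993).

[MQ] T. Mandel, F. Qin, Bracelets bases are theta bases, arXiv:2301.11101.

[MOY] H. Murakami, T. Ohtsuki, S. Yamada, HOMFLY polynomial via an invariant of colored plane graphs, *Enseign. Math.* 44 (1998).

[Qu] H. Queffelec, $\mathfrak{gl}_2$ foam functoriality and skein positivity, preprint (2022).

[QS] H. Queffelec, A. Sartori, Mixed quantum skew Howe duality and link invariants of type A, *J. Pure Appl. Algebra* 223 (2019).

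[QW] H. Queffelec, P. Wedrich, Khovanov homology and categorification of skein modules, arXiv:1806.03416.

[RT] D. Rose, D. Tubbenhauer, HOMFLYPT homology for links in handlebodies via type A Soergel bimodules, arXiv:1908.06878.

[Si] A. Sikora, Skein theory for $SU(n)$-quantum invariants, *Algebr. Geom. Topol.* 5 (2005).

[Th] D. Thurston, Positive basis for surface skein algebras, *Proc. Natl. Acad. Sci. USA* 111 (2014).

[Tu] V. Turaev, Operator invariants of tangles, and $R$-matrices, *Math. USSR Izv.* 35 (1990).

[WW] B. Webster, G. Williamson, A geometric construction of colored HOMFLYPT homology, *Geom. Topol.* 21 (2017).
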